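\documentclass[12pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,mathrsfs}
\usepackage[colorlinks=true,allcolors=blue]{hyperref}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{corollary}[lemma]{Corollary}
\newtheorem{theorem}[lemma]{Theorem}
\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[lemma]{Remark}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\ff}{\mathfrak{f}}
\newcommand{\loc}{\mathrm{loc}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\Nov}{\mathrm{Nov}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\re}{re}
\DeclareMathOperator{\im}{im}
\DeclareMathOperator{\gr}{graph}

\title{Floer cohomology of complex Lagrangians}
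\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
For two compact spin complex Lagrangians in a compact complex symplectic manifold, we show that Floer cohomology is the cohomology of the perverse sheaf of vanishing cycles on their intersection. No hypothesis is made on the singularities of the intersection.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Let $(X,\Omega)$ be a complex symplectic manifold of complex dimension $2n$, and let $L_0,L_1\subset X$ be complex Lagrangian submanifolds. Near a point of $L_0\cap L_1$, one may identify $X$ with $T^*L_1$ so that $L_0$ becomes the graph of $dW$, where $W$ is holomorphic and vanishes at the point. The intersection is then the critical locus of $W$, and it supports the perverse sheaf of vanishing cycles
\begin{equation}\label{eq:PV}
PV_W=\big(R\Gamma_{\{\re W\le 0\}}\Z_{L_1}[n]\big)\big|_{\{W=0\}}.
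\end{equation}
The function $W$ is neither unique nor globally defined. Nevertheless, once square roots of the canonical bundles of $L_0$ and $L_1$ are chosen, the sheaves \eqref{eq:PV} glue to a perverse sheaf $P=P_{L_0,L_1}$ on the whole intersection \cite{BBDJS,Bussi}.

The $L_i$ are also Lagrangian for the real symplectic form $\omega=\re\Omega$, and the square roots are spin structures. So one can ask for their Floer cohomology. Brav, Bussi, Dupont, Joyce and Szendr\H{o}i suggested \cite[Rem.~6.15]{BBDJS} that
\begin{equation}\label{eq:conj}
HF^*(L_0,L_1)\cong H^{*-n}(L_0\cap L_1;P).
\end{equation}
This expectation is the reason that the right hand side serves as a definition of $SL(2,\C)$ Floer homology in \cite{AM}, and it is a starting point for holomorphic Floer theory \cite{DR,KoS}. Solomon and Verbitsky \cite{SV} took an essential step toward it. They showed that on a hyperk\"ahler manifold, for a generic phase of $\Omega$, the strips which define the left hand side can be confined near $L_0\cap L_1$. What remains is to count these strips.

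The count is classical when the intersection is clean \cite{Poz}, or when $L_0$ is globally a graph over $L_1$ \cite{Floer2}. For compact conic Lagrangians in a polarized manifold with a weight one $\C^*$ action, C\^ot\'e, Kuo, Nadler and Shende deduce from their theory of perverse microsheaves that Floer cohomology is the cohomology of a perverse sheaf \cite[App.~B]{CKNS}. The analogue of \eqref{eq:conj} with deformation quantization modules in place of Floer theory is a theorem of Gunningham and Safronov \cite{GS}; see also \cite{Mla}.

\vspace{2mm}
Here we prove \eqref{eq:conj} for arbitrary compact intersections. The main statement is local, and holds over the integers. All Floer groups carry the canonical grading recalled in Section~\ref{sec:complex}.

\begin{theorem}\label{thm:local}
Let $L_0,L_1$ be complex Lagrangian submanifolds of a complex symplectic manifold of complex dimension $2n$, equipped with square roots of their canonical bundles. Let $Z$ be a compact connected component of $L_0\cap L_1$. Then the local Floer cohomology along $Z$, for the form $\re\Omega$, is
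\[
HF^*_{\loc}(L_0,L_1;Z)\cong H^{*-n}(Z;P).
\]
\end{theorem}

For the global statement, choose a quaternionic Hermitian structure $(g,I,J,K)$ on $TX$ with $\Omega=\omega_J+i\omega_K$; no integrability is required. The almost complex structure $J_\theta=\cos\theta\,J-\sin\theta\,K$ tames $\re\Omega$ for $|\theta|<\pi/2$. We write $\Nov_k$ for the Novikov field over a field $k$.

\begin{theorem}\label{thm:global}
Suppose in addition that $L_0$ and $L_1$ are compact, and that either $X$ is compact or $g$ is a complete hyperk\"ahler metric of bounded geometry. For all but countably many $\theta\in(-\pi/2,\pi/2)$, the $L_i$ bound no nonconstant $J_\theta$-holomorphic disks, and the Floer cohomology of $(X,\re\Omega)$ defined using $J_\theta$ satisfies, for every field $k$,
\[
HF^*(L_0,L_1;\Nov_k)\cong H^{*-n}(L_0\cap L_1;P\otimes k)\otimes_k\Nov_k .
\]
\end{theorem}

Replacing $\Omega$ by $e^{i\theta}\Omega$ does not change $P$, and the theorem then covers the compatible structures considered in \cite{SV}. Allowing tame structures means that no phase of $\Omega$ has to be excluded. By Hamiltonian invariance:

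\begin{corollary}
In the situation of Theorem~\ref{thm:global}, let $\varphi$ be a compactly supported Hamiltonian diffeomorphism of $(X,\re\Omega)$ with $\varphi(L_0)$ transverse to $L_1$. Then $\varphi(L_0)\cap L_1$ has at least $\sum_j\dim_k H^j(L_0\cap L_1;P\otimes k)$ points.
\end{corollary}

Our isomorphisms are of graded groups. We do not compare products, and we do not treat noncompact intersections such as those of \cite{AM}.

\vspace{2mm}
The difficulty is that there is usually no polarization near $Z$ transverse to both Lagrangians, so Floer theory does not reduce to the Morse theory of a function. We get around this with the idea of \cite{CKNS}: complex Lagrangians are canonically graded, microsheaves on them are governed by spin structures, and the sheaves of morphisms between these microsheaves are perverse. Morphisms of perverse sheaves glue, so the comparison with $P$ can be made one chart at a time, with no higher coherences to check.

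There are three steps. In Section~\ref{sec:real} we express local Floer cohomology as the cohomology of a sheaf of microlocal morphisms. This uses the theorem of Ganatra, Pardon and Shende \cite{GPS3}, applied to a doubled Legendrian as in \cite{Gui,GPS3,NS}. (For closed exact Lagrangians in cotangent bundles there are related statements in \cite{NZ,Ike,Vit}; our germs need not extend to such Lagrangians.) In Section~\ref{sec:glue} we identify this sheaf with $P$ up to a rank one local system, by deforming one chart into another; such deformations are used in \cite{BBDJS,GS}. Finally we show that the local system is trivial, by testing against Lagrangians which meet $L_0$ cleanly along circles.

\section{Complex Lagrangians and vanishing cycles}\label{sec:complex}

We fix $X,L_0,L_1,Z$ as in Theorem~\ref{thm:local}, with $n\geq1$. We write $K_i^{1/2}$ for the chosen square roots. The holomorphic cotangent bundle of $L_1$ is identified with the real one by taking real parts of covectors.

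\subsection{Gradings and spin structures}
The group $Sp(2n,\C)$ and the complex Lagrangian Grassmannian are simply connected. Consequently $(X,\omega)$ has a canonical grading, which agrees with the one given by any complex polarization, and every complex Lagrangian is canonically graded \cite[Sec.~3]{CKNS}. We will need one consequence. Take a real Weinstein neighborhood of $L_1$ whose fibers have complex tangent planes along $L_1$, and suppose $L_0$ is transverse to the fiber at $z\in Z$. Then near $z$ the canonical grading of $L_0$ is the standard grading of a graph. Indeed, $T_zL_0$ is joined to $T_zL_1$ through complex Lagrangian planes transverse to the fiber.

Let $\widetilde Z$ be the space of pairs $(z,\ell)$, where $z\in Z$ and $\ell\subset T_zX$ is a complex Lagrangian plane transverse to both $T_zL_0$ and $T_zL_1$. Each fiber of $\widetilde Z\to Z$ is the complement of a complex hypersurface, possibly empty, in an affine space. So the fibers are connected, and so is $\widetilde Z$.

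Projection along $\ell$ is an isomorphism $T_zL_0\to T_zL_1$. Its determinant has two square roots relating $K_0^{1/2}$ and $K_1^{1/2}$; equivalently, the isomorphism has two lifts to the spin structures. They form a double cover of $\widetilde Z$, and we write $Q$ for the associated rank one local system over $\Z$.

\subsection{The perverse sheaf}
A \emph{holomorphic chart} at $z\in Z$ is a germ of holomorphic symplectomorphism $\chi:X\to T^*L_1$ which is the identity on $L_1$. Let $\ell_\chi\subset T_zX$ correspond to the cotangent fiber. We call $\chi$ \emph{transverse} if $(z,\ell_\chi)\in\widetilde Z$. Every point of $\widetilde Z$ arises in this way. For transverse $\chi$ we have $\chi(L_0)=\gr(dW_\chi)$ with $W_\chi(z)=0$. The Jacobian ideal of $W_\chi$ is the ideal of the analytic subspace $L_0\cap L_1\subset L_1$. The chart gives a local section of $\widetilde Z\to Z$, along which $Q$ pulls back to a local system $Q_\chi$.

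We use only the following properties of $P$. The second is the case of codimension zero of the compatibility with embeddings of critical charts.

\begin{theorem}[{\cite[Thm.~6.9]{BBDJS}, \cite{Bussi}}]\label{thm:P}
For each transverse holomorphic chart $\chi$ at $z$ there is an isomorphism, defined near $z$,
\[
\beta_\chi:P\xrightarrow{\sim}Q_\chi\otimes PV_{W_\chi}.
\]
Let $\chi'$ be another such chart. Suppose $\psi$ is a germ of biholomorphism of $L_1$ with $W_{\chi'}\circ\psi=W_\chi$, which restricts to the identity on the analytic subspace $L_0\cap L_1$. Then $\beta_{\chi'}\beta_\chi^{-1}$ is the tensor product of $\psi_*$ with the isomorphism $Q_\chi\to Q_{\chi'}$ induced by $\det d\psi$.
\end{theorem}

Let $\delta_u$ denote multiplication by $u$ in the cotangent fibers. If $\kappa$ is a germ of symplectomorphism of a cotangent bundle which is the identity on the zero section, then
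\begin{equation}\label{eq:scale}
\kappa^u=\delta_u^{-1}\circ\kappa\circ\delta_u
\end{equation}
is another. The family extends smoothly over $u=0$, with $\kappa^0=\id$. We call it the \emph{scaling path} of $\kappa$. For holomorphic $\kappa$, we may take $u\in\C$.

\begin{lemma}\label{lem:path}
Any two transverse holomorphic charts at $z$ are joined by a smooth path $\chi_u$, $u\in[0,1]$, of such charts. Along any such path there are germs of biholomorphisms $\psi_u$ of $L_1$, smooth in $u$ and restricting to the identity on $L_0\cap L_1$, such that $\psi_0=\id$ and $W_{\chi_u}\circ\psi_u=W_{\chi_0}$. Moreover,
\begin{equation}\label{eq:betapath}
\beta_{\chi_u}\beta_{\chi_0}^{-1}=(\text{parallel transport in }Q)\otimes(\psi_u)_* .
\end{equation}
\end{lemma}

\begin{proof}
Given $\chi,\chi'$, put $\kappa=\chi'\chi^{-1}$. The chart $\kappa^u\chi$ is transverse unless $u$ is a root of a certain polynomial, which does not vanish at $0$ or $1$. Join $0$ to $1$ in $\C$ avoiding the roots.

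Now let $\chi_u$ be any path, and write $W_u=W_{\chi_u}$. The isotopy $\chi_u\chi_0^{-1}$ fixes the zero section pointwise, so it has a holomorphic Hamiltonian vanishing there to second order. The Hamilton--Jacobi equation therefore takes the form
\[
\partial_uW_u=\sum a_{ij}(x,u)\,\partial_iW_u\,\partial_jW_u .
\]
Let $\psi_u$ be the flow of $-\sum a_{ij}\,\partial_jW_u\,\partial_i$. Then $W_u\circ\psi_u$ is independent of $u$. The coefficients of this vector field lie in the ideal of $L_0\cap L_1$, so $\psi_u$ is the identity on this subspace. Apply Theorem~\ref{thm:P}. The isomorphism $Q_{\chi_0}\to Q_{\chi_u}$ is continuous in $u$ and starts at the identity, so it is parallel transport.
\end{proof}

\begin{remark}
Rotating the half plane in \eqref{eq:PV} gives isomorphisms $PV_W\cong PV_{e^{i\theta}W}$, which commute with the maps $\psi_*$. So $P$ does not depend on the phase of $\Omega$, or on the sign convention for $W$.
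\end{remark}

\section{Local Floer cohomology}\label{sec:floer}

We recall the construction of \cite{Floer1,Oh,Poz}, with signs and gradings as in \cite{FOOO,Seidel}. In this section $(X,\omega)$ may be any graded real symplectic manifold, and $L_0,L_1$ are graded spin Lagrangian submanifolds, not necessarily closed.

\begin{definition}
A compact open subset $C\subset L_0\cap L_1$ is \emph{isolated} if, on a neighborhood $U$ of $C$, we can write $\omega=d\lambda$ and $\lambda|_{L_i}=df_i$, with $f_0=f_1$ on $C$.
\end{definition}

Take $U$ relatively compact and so small that its closure meets $L_0\cap L_1$ only in $C$. Make a small Hamiltonian perturbation achieving transversality, and choose generic tame almost complex structures. By Stokes' theorem, the energy of strips contained in $U$ tends to zero with the perturbation. By Gromov compactness they then lie in any prescribed smaller neighborhood of $C$. Counting them defines a finite complex of free abelian groups. Its cohomology $HF^*_\loc(L_0,L_1;C)$ depends only on the germ of the data along $C$. It has the following standard properties.

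\begin{enumerate}
\item[(F1)] Suppose $X$ is Liouville, and the $L_i$ are exact, conic at infinity, and disjoint at infinity. If the action is constant on $C=L_0\cap L_1$, then $HF^*(L_0,L_1)=HF^*_\loc(L_0,L_1;C)$. Indeed, all strips then have small energy.
\item[(F2)] Taking the product with a pair of transverse lines in $\R^2$ changes $HF^*_\loc$ only by a shift, the degree of their intersection point.
\item[(F3)] Let $M$ be spin, and let $L_0=\gr(df)$ and $L_1=\gr(dg)$ in $T^*M$ have the standard gradings. Give $L_1$ the spin structure of $M$, and $L_0$ the one which differs from it by a rank one local system $c$. If $g-f$ has a Morse--Bott minimum along a closed submanifold $C$, then $HF^*_\loc(L_0,L_1;C)=H^*(C;c)$.
\end{enumerate}
Our conventions for the order of the arguments are those of \cite{GPS3}.

\begin{lemma}\label{lem:isolated}
In the situation of Theorem~\ref{thm:local}, the set $Z$ is isolated for $\re\Omega$, and likewise for $\im\Omega$. For $\lambda$ one may take the canonical form of any Weinstein neighborhood of $L_1$, with $f_1=0$.
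\end{lemma}

\begin{proof}
The closed form $\lambda|_{L_0}$ vanishes at every point of $Z$. The set $Z$ is compact analytic, so it has a subanalytic triangulation and is a deformation retract of a neighborhood in $L_0$. Every loop in that neighborhood is homotopic to a piecewise smooth loop in $Z$. So $\lambda|_{L_0}$ is exact there, and its primitive is constant on $Z$.
\end{proof}

\section{Microsheaves in the real setting}\label{sec:real}

No complex geometry is used in this section. Sheaves are complexes of sheaves of abelian groups, and $\mu sh$ is the sheaf of categories of microsheaves, as reviewed in \cite[Sec.~4]{CKNS}. Its sheaves of morphisms are the $\mu hom$ of \cite{KS}.

\subsection{Microlocal morphisms}
Fix a closed connected spin manifold $M$. We use coordinates $(x,p,t)$ on $J^1M=T^*M\times\R$, with contact form $dt+p\,dx$. Put $B=M\times(\R/A\Z)$, where $A$ is large compared to all other data. The covector $p\,dx+dt$ identifies $\{|t|<A/2\}\subset J^1M$ with an open subset of $S^*B$. For a function $g$ on $M$, write
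\[
Y_g=\{t+g=0\}\subset B,\qquad \Lambda_g=\{p=dg,\ t+g=0\}\subset J^1M .
\]
For a sheaf $F$ on $B$, we define a sheaf on $M\cong Y_g$ by
\[
\cP_g(F)=\big(R\Gamma_{\{t+g\ge0\}}F\big)\big|_{Y_g}.
\]
This is the restriction of $\mu hom(\Z_{Y_g},F)$ to $\Lambda_g$ \cite[Ch.~IV]{KS}. So it depends only on the microsheaf defined by $F$, and is supported on $\Lambda_g\cap ss(F)$. By base change,
\begin{equation}\label{eq:V}
\cP_g(\Z_{Y_f})=\big(R\Gamma_{\{g-f\ge0\}}\Z_M\big)\big|_{\{f=g\}}.
\end{equation}
We write $V(f)=\cP_0(\Z_{Y_f})$. For holomorphic $W$, comparison with \eqref{eq:PV} gives
\begin{equation}\label{eq:VPV}
V(\re W)=PV_W[-n]
\end{equation}
near any critical point at which $W=0$.

A sheaf whose microsupport is a smooth Legendrian is \emph{simple} along it if its microstalks are shifts of $\Z$. Where that Legendrian is an open piece of some $\Lambda_f$, a simple sheaf is isomorphic as a microsheaf to $E\otimes\Z_{Y_f}$, for a unique shifted rank one local system $E$ \cite[Prop.~6.6.1]{KS}.

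\subsection{Sheaves from Lagrangians}
We write $\cW(T^*B,\ff)$ for the partially wrapped Fukaya category over $\Z$, with stop $\ff$. As $B$ is spin, its objects may be taken to be \emph{branes}: graded spin exact Lagrangians, conic at infinity. They are required to be disjoint from $\ff$ at infinity.

\begin{theorem}[{\cite[Thm.~1.1]{GPS3}}]\label{thm:GPS}
For $B$ real analytic and $\ff\subset S^*B$ closed, subanalytic and isotropic, there is an equivalence
\[
\operatorname{Perf}\cW(T^*B,\ff)^{op}\simeq sh_\ff(B)^c .
\]
It carries linking disks to corepresentatives of microstalks. It carries the cotangent fiber at a point $q$ outside the front of $\ff$ to a corepresentative of the stalk at $q$.
\end{theorem}

We will apply this to a smooth closed Legendrian $\ff$ and a single point $q$. No analyticity is then needed. Indeed, a small contact isotopy makes $\ff$ analytic \cite[Cor.~6.25]{CE} while keeping its front away from $q$. The isotopy induces an equivalence of Fukaya categories, and by \cite{GKS} an equivalence of sheaf categories. These respect linking disks, microstalks, and the fiber and stalk at $q$.

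Let $K$ be a brane whose boundary at infinity $\partial K$ is a union of components of $\ff$. A small negative Reeb pushoff $K^-$ is an object of $\cW(T^*B,\ff)$. Let $F_K$ be the corresponding sheaf.

\begin{lemma}\label{lem:FK}
The microsupport of $F_K$ at infinity is $\partial K$, and $F_K$ is simple along it. Its stalk at $q$ has cohomology $HF^*(K,T_q^*B)$. If $K'$ is another such brane and $\partial K\cap\partial K'=\varnothing$, then
\[
H^*\Hom(F_{K'},F_K)\cong HF^*(K,K').
\]
\end{lemma}

\begin{proof}
The positive isotopy from $K^-$ toward $K$ leaves every compact subset of $S^*B\setminus\ff$. So it is a cofinal wrapping \cite[Lem.~2.2]{GPS2}, and $HW^*(K^-,D)=HF^*(K,D)$ for every brane $D$ which is an object of $\cW(T^*B,\ff)$. A small linking disk $D$ meets $K$ transversely in one point if it links $\partial K$, and otherwise misses $K$. This computes the microstalks of $F_K$. For the other assertions, take $D=T_q^*B$ and $D=(K')^-$.
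\end{proof}

\subsection{Comparison with local Floer cohomology}
Let $\Lambda\subset J^1M$ be a closed graded spin Legendrian. We call a smooth function $g$ on $M$ \emph{admissible} if $C_g=\Lambda\cap\Lambda_g$ is open in $\Lambda\cap\{p=dg\}$. In this case a neighborhood of $C_g$ in $\Lambda$ projects to an embedded Lagrangian $N_g\subset T^*M$, and $C_g$ is an isolated subset of $N_g\cap\gr(dg)$. We give $\gr(dg)$ the standard grading and the spin structure of $M$.

\begin{proposition}\label{prop:real}
Fix a finite set of admissible functions. There is a sheaf $F$ on $B$, simple along $\Lambda$, such that for every $g$ in the set,
\[
HF^*_\loc(N_g,\gr(dg);C_g)\cong H^*(M;\cP_g(F)).
\]
Any part of the microsupport of $F$ at infinity other than $\Lambda$ is disjoint from $\Lambda$ and from the $\Lambda_g$.
\end{proposition}

It is important that a single sheaf serves for all the functions.

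\begin{proof}
Choose $\varepsilon>0$ smaller than the length of every Reeb chord of $\Lambda$. By admissibility and compactness, we may also arrange that for each $g$,
\begin{equation}\label{eq:gap}
\text{no point of $\Lambda$ has $p=dg$ and $0<|t+g|\le2\varepsilon$.}
\end{equation}

\emph{The branes.} Let $\gamma$ be a U-shaped embedded curve in $\{(b,\tau)\mid 0\le b\le\varepsilon,\ \tau\ge1\}$. We take its ends to be vertical rays at $b=0$ and $b=\varepsilon$, and its part over $[\varepsilon/4,3\varepsilon/4]$ to be the segment $\tau=1$. Put
\[
K=\big\{\,\tau(p\,dx+dt)\in T^*_{(x,t+b)}B\ \big|\ (x,p,t)\in\Lambda,\ (b,\tau)\in\gamma\,\big\}\cong\Lambda\times\R .
\]
The canonical one-form restricts to $\tau\,db$, so $K$ is an exact Lagrangian. It is embedded by the choice of $\varepsilon$. Its boundary at infinity consists of $\Lambda$ and the translate of $\Lambda$ by $\varepsilon$ in the $t$ direction. Over the horizontal segment, $K$ is locally the product of the Lagrangian projection of $\Lambda$ with the line $\{\tau=1\}\subset T^*\R$. We give it the product grading and spin structure there; these extend uniquely.

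For each $g$, choose $c_g^-\in(-\varepsilon,0)$ and $c_g^+\in(\varepsilon/4,3\varepsilon/4)$. Let $S_g^\pm$ be the conormal bundle of the hypersurface $Y_g^\pm=\{t+g=c_g^\pm\}$. The shear $(x,t)\mapsto(x,t+g(x))$ is isotopic to the identity, and carries $S_g^\pm$ to the product of the zero section of $T^*M$ with a cotangent fiber of the circle. We give $S_g^\pm$ the corresponding product brane structure. We grade the fiber so that, by (F1)--(F3),
\begin{equation}\label{eq:zero}
HF^*(S_g^\pm,0_B)=H^*(M),
\end{equation}
where $0_B$ is the zero section.

By \eqref{eq:gap}, the $\partial S_g^\pm$ are disjoint from $\partial K$. By Sard's theorem, they are disjoint from each other for generic $c_g^\pm$. Let $\ff$ be the union of all these Legendrians, and let $q$ be a point with $t=A/2$.

\emph{The sheaves.} By Lemma~\ref{lem:FK}, the sheaf $F_{0_B}$ is a shifted rank one local system. We tensor the equivalence with its inverse, so that $F_{0_B}=\Z_B$.

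The sheaf $F_{S_g^\pm}$ is locally constant on the connected set $B\setminus Y_g^\pm$, and its stalk at $q$ vanishes. Its microsupport lies in the conormal bundle of $Y_g^\pm$, along which it is simple. So it has the form $e[d]$, for a rank one local system $e$ on $Y_g^\pm$ \cite[Prop.~5.4.4]{KS}. Lemma~\ref{lem:FK} and \eqref{eq:zero} give $H^{*+d}(M;e)\cong H^*(M)$. Passing to coefficients $\Z/2$ and looking at the lowest degree shows $d=0$. Then $H^0(M;e)\ne0$, so $e$ is trivial. Thus $F_{S_g^\pm}=\Z_{Y_g^\pm}$.

Put $F=F_K$. It has the asserted microsupport by Lemma~\ref{lem:FK} and \eqref{eq:gap}.

\emph{The comparison.} Fix $g$, and let $G$ be the pushforward of $F$ along the proper map $t+g:B\to\R/A\Z$. By \eqref{eq:gap}, the only nonzero covectors in $ss(G)$ over $(-\varepsilon,\varepsilon)$ are positive ones at $0$. In particular $G$ is locally constant near $c_g^\pm$, and Lemma~\ref{lem:FK} gives
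\[
HF^*(K,S_g^\pm)\cong H^*\Hom(\Z_{Y_g^\pm},F)=H^{*-1}(G_{c_g^\pm}).
\]
By \eqref{eq:gap} again, $K\cap S_g^-=\varnothing$, so $G_{c_g^-}=0$. It follows that
\[
G_{c_g^+}\cong G_0\cong\big(R\Gamma_{[0,\varepsilon)}G\big)_0\cong R\Gamma(M;\cP_g(F)),
\]
where the last step is proper base change.

On the other hand, $K\cap S_g^+$ is a copy of $C_g$, lying over the point $(c_g^+,1)\in\gamma$. The action is constant on it. After the shear, the germ of $(K,S_g^+)$ along this set is the product of the pair $(N_g,\gr(dg))$, translated by $-dg$, with a horizontal and a vertical line in $T^*\R$. By (F1) and (F2), $HF^*(K,S_g^+)$ is $HF^*_\loc(N_g,\gr(dg);C_g)$, up to a shift which does not depend on $g$. We absorb the total shift into $F$.
\end{proof}

\subsection{Change of chart}\label{sec:chart}
Let $N\subset T^*M$ be a Lagrangian through a point $z$ of the zero section. Suppose $F$ is simple along the Legendrian lift of $N$ through $(z,0,0)$, and has no other microsupport near this point. A \emph{chart} at $z$ is a germ $\chi$ of symplectomorphism of $T^*M$ which is the identity on the zero section. It is \emph{transverse} if $\chi(N)=\gr(df_\chi)$ near $z$; we normalize $f_\chi(z)=0$.

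The scaling path \eqref{eq:scale} joins $\chi$ to the identity, and is generated by a Hamiltonian vanishing to second order on the zero section. Lift it to $J^1M$ and cut it off away from $(z,0,0)$. This gives a contact isotopy of $S^*B$ fixing $\Lambda_0$ pointwise. Let $\Phi_\chi$ be its quantization \cite{GKS}. The isotopy preserves $ss(\Z_{Y_0})$, so canonically $\Phi_\chi\Z_{Y_0}=\Z_{Y_0}$.

If $\chi$ is transverse, then near $(z,0,0)$ we have an isomorphism of microsheaves $\Phi_\chi F\cong E_\chi\otimes\Z_{Y_{f_\chi}}$, with $E_\chi$ a shifted rank one local system. Since $\Phi_\chi$ induces an equivalence of sheaves of categories, it gives an isomorphism of sheaves of morphisms, defined near $z$:
\begin{equation}\label{eq:alpha}
\alpha_\chi:\cP_0(F)\xrightarrow{\sim}E_\chi\otimes V(f_\chi).
\end{equation}

\begin{lemma}\label{lem:family}
Let $\chi_u$ be a smooth family of transverse charts, parameterized by a cube $I$. Write $f_u=f_{\chi_u}$.
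\begin{enumerate}
\item The $E_{\chi_u}$ are the restrictions of a shifted local system on the product of $I$ with a neighborhood of $z$.
\item Let $I=[0,1]$. Suppose $\psi_u$ is a smooth family of germs of diffeomorphisms of $M$, fixing $N\cap M$ pointwise, with $\psi_0=\id$ and $f_u\circ\psi_u=f_0$. Then
\[
\alpha_{\chi_u}\alpha_{\chi_0}^{-1}=(\text{parallel transport in }E)\otimes(\psi_u)_* .
\]
\end{enumerate}
\end{lemma}

\begin{proof}
Quantize with parameters \cite[Rem.~3.9]{GKS}. Convolution relative to $I$ gives an autoequivalence $\widehat\Phi$ of sheaves on $B\times I$. It commutes with restriction to the slices $B\times\{u\}$, on which it induces $\Phi_{\chi_u}$, and it fixes $\Z_{Y_0\times I}$. Near the points in question, $\widehat\Phi(F\boxtimes\Z_I)$ is simple along the conormal of $\{t+f_u(x)=0\}$. So as a microsheaf it is a shifted rank one local system $E$ on this hypersurface. The slices are noncharacteristic, so $E$ restricts to $E_{\chi_u}$. This proves (1).

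Put $f(x,u)=f_u(x)$. Applying $\widehat\Phi$ to sheaves of morphisms gives an isomorphism
\[
\widehat\alpha:\cP_0(F)\boxtimes\Z_I\xrightarrow{\sim}E\otimes V(f).
\]
In the situation of (2), the diffeomorphism $(x,u)\mapsto(\psi_u(x),u)$ identifies $V(f)$ with $V(f_0)\boxtimes\Z_I$, and is the identity on the support. In particular, the formation of both sides commutes with restriction to slices. Since $\widehat\Phi$ does too, $\widehat\alpha$ restricts over $u$ to $\alpha_{\chi_u}$.

After this identification, and the trivialization of $E$ along $I$, the map $\widehat\alpha$ is a morphism between two sheaves pulled back from a neighborhood of $z$. Pullback along the projection which forgets $I$ is fully faithful. So the restriction of this morphism over $u$ is independent of $u$, which is (2).
\end{proof}

The same argument, applied to a constant chart and a family of cutoffs, shows that $E_\chi$ and $\alpha_\chi$ do not depend on the cutoff.

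\section{Microsheaves in the complex setting}\label{sec:glue}

We return to the situation of Theorem~\ref{thm:local}.

\subsection{Passing to a cotangent bundle}
Let $\Gamma\subset Z$ be the one-skeleton of a triangulation. The map $\widetilde Z\to Z$ is the restriction of an affine bundle to an open set, and has nonempty connected fibers. So it admits a continuous section over $\Gamma$. Approximate and extend this section to a smooth field of complex Lagrangian complements to $TL_1$, near $Z$. Choose a real Weinstein neighborhood of $L_1$ whose fibers are tangent to this field. We write $s:\Gamma\to\widetilde Z$ for the section given by these fibers.

Take a compact connected neighborhood of $Z$ in $L_1$ with smooth boundary. Let $M$ be its double, or the neighborhood itself if the boundary is empty. The spin structure extends to $M$. From now on we regard a neighborhood of $Z$ in $X$ as a subset of $T^*M$.

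Let $N$ be a small compact connected neighborhood of $Z$ in $L_0$, with smooth boundary, meeting the zero section only in $Z$. By Lemma~\ref{lem:isolated}, it has a Legendrian lift to $J^1M$ on which $t=0$ along $Z$. The projection $N\to M$ is a local diffeomorphism along $\Gamma$, and is the identity on $\Gamma$. So a neighborhood of $\Gamma$ in the lift is $\Lambda_f$, for a function $f$ on a connected neighborhood $M_\Gamma\subset M$ of $\Gamma$.

\begin{lemma}\label{lem:closed}
There is a closed graded spin Legendrian $\Lambda\subset J^1M$ which contains a neighborhood of $Z$ in the lift of $N$, with its grading and spin structure. The function $0$ is admissible for $\Lambda$, and $C_0=Z$.
\end{lemma}

\begin{proof}
Choose $\rho:N\to[0,1]$ equal to $1$ near $Z$, and vanishing exactly on $\partial N$, transversely. Identify a neighborhood of the lift of (a slight enlargement of) $N$ with a neighborhood of the zero section in its jet bundle, preserving contact forms. For small $a>0$, let $\Lambda$ be the Legendrian with generating family
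\[
a\big(1+\tfrac32\rho(y)v-\tfrac12v^3\big),\qquad y\in N,\quad v\in\R .
\]
Its front consists of the two sheets $t=a(1\pm\rho^{3/2})$, joined in a cusp over $\partial N$. It is embedded, and near $Z$ the lower sheet is the zero section.

Since $\Lambda$ has a generating family over $N$, and $N$ is graded, the grading extends to $\Lambda$. Since $\Lambda\cong\{v^2=\rho\}$ is a two-sided hypersurface in $N\times\R$, the spin structure extends too. Outside a neighborhood of $Z$, the Lagrangian $N$ is bounded away from the zero section of $T^*M$. So for small $a$, the set $\Lambda\cap\{p=0\}$ consists of two copies of $Z$, at $t=0$ and $t=2a$.
\end{proof}

Shrink $M_\Gamma$ so that $\Lambda_f\subset\Lambda$. Choose finitely many submanifolds $C\subset M_\Gamma$: one point, and embedded circles generating $H_1(M_\Gamma;\Z/2)$. For each, choose a function $g_C$ on $M$ which equals $f+\operatorname{dist}(\cdot,C)^2$ near $C$. Over a small neighborhood of $C$, the Legendrians $\Lambda_{g_C}$ and $\Lambda$ meet only in the lift of $C$, because $\Lambda$ is embedded. Elsewhere we make them disjoint by choosing $g_C$ generic. Then $g_C$ is admissible, and $C_{g_C}=C$.

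Let $F$ be the sheaf given by Proposition~\ref{prop:real} for the function $0$ and the functions $g_C$. Put $\cP=\cP_0(F)$. This is a sheaf supported on $Z$, and
\begin{equation}\label{eq:HFP}
HF^*_\loc(L_0,L_1;Z)\cong H^*(Z;\cP).
\end{equation}

\subsection{Microstalks and spin structures}
Using the Weinstein neighborhood, we regard holomorphic charts as charts in the sense of Section~\ref{sec:chart}. For these, $f_\chi=\re W_\chi$.

Suppose two charts at $z$ have the same vertical plane $\ell$. They differ by a germ $\kappa$ with $d\kappa_z=\id$, and the whole scaling path of $\kappa$ has this property. So the charts with given vertical plane form a smoothly contractible space. By Lemma~\ref{lem:family}(1), the stalks $(E_\chi)_z$ therefore depend only on $(z,\ell)$, and form a shifted rank one local system $E$ on $\widetilde Z$.

\begin{lemma}\label{lem:sign}
The local system $E$ is in degree zero, and $s^*E\cong s^*Q$.
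\end{lemma}

\begin{proof}
Along the section $s$ we may use the identity chart. So $s^*E$ is the restriction to $\Gamma$ of the shifted local system $E_\Gamma$ on $M_\Gamma$ for which $F\cong E_\Gamma\otimes\Z_{Y_f}$ along $\Lambda_f$.

Let $c$ be the local system on $M_\Gamma$ which compares the spin structures of $L_0=\gr(df)$ and of $M$. At points of $\Gamma$, the differential of the projection $L_0\to M$ is projection along the plane given by $s$. So $c|_\Gamma=s^*Q$. As noted in Section~\ref{sec:complex}, the grading of $\gr(df)$ is the standard one.

For each of our submanifolds $C$, formula \eqref{eq:V} gives $\cP_{g_C}(F)=E_\Gamma|_C$. Proposition~\ref{prop:real} and (F3) now give
\[
H^*(C;c)\cong H^*(C;E_\Gamma).
\]
When $C$ is the point, this shows that $E_\Gamma$ is in degree zero. The same is then true of $E$, as $\widetilde Z$ is connected. The two rank one local systems on a circle are distinguished by their cohomology. So $c$ and $E_\Gamma$ have the same monodromy around each of our circles, and hence are isomorphic.
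\end{proof}

\subsection{Gluing}

\begin{proposition}\label{prop:glue}
There is an isomorphism $\cP[n]\cong P|_Z$.
\end{proposition}

\begin{proof}
Let $\chi$ be a transverse holomorphic chart at $z$, and let $e:Q\to E$ be an isomorphism at $(z,\ell_\chi)$. By \eqref{eq:VPV}, we obtain a germ at $z$ of an isomorphism
\[
b(\chi,e):\ P\xrightarrow{\ \beta_\chi\ }Q_\chi\otimes PV_{W_\chi}\xrightarrow{\ e\otimes1\ }E_\chi\otimes V(f_\chi)[n]\xrightarrow{\ \alpha_\chi^{-1}\ }\cP[n].
\]
In particular $\cP[n]$ is perverse. So the local isomorphisms $P\to\cP[n]$ form a sheaf of sets on $Z$ \cite[Cor.~2.1.22]{BBD}.

The germ $b(\chi,e)$ is unchanged when $\chi$ moves along a path of transverse holomorphic charts and $e$ is parallel transported. Indeed, the maps $\psi_u$ of Lemma~\ref{lem:path} satisfy the hypotheses of Lemma~\ref{lem:family}(2). The factors $(\psi_u)_*$ which appear there and in \eqref{eq:betapath} cancel.

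Any two transverse holomorphic charts at $z$ are joined by such a path. Hence the pair of germs $\{\pm b(\chi,e)\}$ depends only on $z$. The two germs are distinct, because $PV_W\otimes\Q$ has nonzero stalk at every critical point of $W$ \cite{ACampo}. A representative of $b(\chi,e)$ gives germs of the same kind at all nearby points of $Z$. So these pairs form a double cover $\mathcal E\to Z$, whose sections are isomorphisms $P\to\cP[n]$.

Every point of $\widetilde Z$ near $(z,\ell_\chi)$ is obtained by moving the base point and composing $\chi$ with a small linear shear. So the invariance just established shows that $e\mapsto b(\chi,e)$ is continuous on $\widetilde Z$. It identifies the double cover of isomorphisms $Q\to E$ with the pullback of $\mathcal E$ to $\widetilde Z$. Restricting along $s$ and using Lemma~\ref{lem:sign}, we find that $\mathcal E$ is trivial over $\Gamma$. A double cover which is trivial on the one-skeleton is trivial. Either of its sections is the desired isomorphism.
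\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:local}]
Combine \eqref{eq:HFP} with Proposition~\ref{prop:glue}.
\end{proof}

\section{Global Floer cohomology}\label{sec:global}

We now assume the hypotheses of Theorem~\ref{thm:global}, which ensure Gromov compactness. We write $Z$ for the whole of $L_0\cap L_1$; it has finitely many components. Let $U$ be a neighborhood of $Z$ as in Section~\ref{sec:floer}. By Lemma~\ref{lem:isolated}, we may assume that on $U$ the form $\Omega$ has a smooth complex primitive, whose restrictions to the $L_i$ have primitives vanishing on $Z$. These define a complex valued action $\mathcal A$ for paths in $U$ from $L_0$ to $L_1$. It tends to zero as the length of the path does.

The following is due to Solomon and Verbitsky \cite{SV} in the hyperk\"ahler case. We include the argument in the form we need.

\begin{lemma}\label{lem:SV}
For all but countably many $\theta$, every $J_\theta$-holomorphic sphere, disk with boundary on $L_0$ or $L_1$, or finite energy strip with boundary on $(L_0,L_1)$, is constant.
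\end{lemma}

\begin{proof}
We have $\Omega(v,J_\theta v)=e^{-i\theta}|v|^2$. So a nonconstant $J_\theta$-holomorphic curve $u$ has $\int u^*\Omega\in e^{-i\theta}\R_{>0}$. It suffices to show that these integrals lie in a countable set independent of $\theta$. For spheres and disks, they are periods of $\Omega$, absolute or relative to $L_i$.

For a finite energy strip, $|du|\to0$ at both ends, so the ends lie in $U$. Truncate the strip at two paths far out in the ends. By Stokes' theorem, $\int u^*\Omega$ is the integral over the truncated strip, corrected by the values of $\mathcal A$ on these two paths. This quantity is invariant under homotopies of truncated strips with ends in $U$. There are only countably many homotopy classes.
\end{proof}

Fix such a $\theta$ with $|\theta|<\pi/2$. To define Floer cohomology, take a nondegenerate compactly supported Hamiltonian $H$, and a generic path $J_t$ of tame almost complex structures, equal to $J_\theta$ at $t=0,1$ and outside a compact set. There is no disk bubbling, by Lemma~\ref{lem:SV}. Since $c_1(X)=0$, sphere bubbling occurs only in codimension two \cite{HS}. Counting strips with weight $T^{\text{energy}}$ thus gives a finite free complex $CF(H,J_t)$ over the valuation ring $R\subset\Nov_k$. The cohomology of $CF(H,J_t)\otimes_R\Nov_k$ is $HF^*(L_0,L_1;\Nov_k)$. For two choices of data, there are continuation maps over $R$ in both directions. Their composite is homotopic to $T^\sigma$, where $\sigma$ is the Hofer norm of the difference of the Hamiltonians.

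\begin{proof}[Proof of Theorem~\ref{thm:global}]
Fix an energy bound $D$. We claim that if $(H,J_t)$ is sufficiently close to $(0,J_\theta)$, then all strips of energy at most $D$ lie in $U$. If not, take a sequence of counterexamples, and translate each so that it leaves $U$ at a point with first coordinate $0$. By Lemma~\ref{lem:SV} no bubbles form, and a subsequence converges on compact sets to a constant strip. Its value lies in $Z$ but not in $U$, which is absurd.

The energy of a strip in $U$ is the difference of the local actions of its endpoints. These actions are at most $1$ in absolute value for small $H$. Rescale each generator by the corresponding power of $T$. For $D>2$, we obtain a finite free complex $C$ over $R$, with the same cohomology over $\Nov_k$, and with differential
\[
d=d_\loc+T^{D-2}d',
\]
where $d_\loc$ is the local Floer differential over $k$, and $d'$ is defined over $R$. In each degree, the number of elementary divisors of $d$ which are units is therefore the rank of $d_\loc$. Every other nonzero elementary divisor has valuation at least $D-2$.

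Now fix one reference pair $(H^0,J^0_t)$. The torsion in the cohomology of $CF(H^0,J^0_t)$ is killed by some $T^{\sigma_0}$. Continuation and rescaling give chain maps $C\to CF(H^0,J_t^0)\to C$ whose composite is homotopic to $T^{\sigma_1}$, where $\sigma_1$ may be taken independent of $D$ and of the small Hamiltonian $H$. So $T^{\sigma_0+\sigma_1}$ kills the torsion in $H^*(C)$. Taking $D>\sigma_0+\sigma_1+2$, we conclude that all nonzero elementary divisors of $d$ are units.

Thus $d$ and $d_\loc$ have the same rank in each degree. So $HF^*(L_0,L_1;\Nov_k)$ has the same graded dimension as the sum, over the components of $Z$, of the local Floer cohomologies with coefficients in $k$. By Theorem~\ref{thm:local} and the universal coefficient theorem, this sum is $H^{*-n}(Z;P\otimes k)$.
\end{proof}

\end{document}
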